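\documentclass[10pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\ca}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\WW}{\mathfrak{W}}
\newcommand{\rr}{\mathrm{R}}
\newcommand{\dl}{\mathrm{L}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cExt}{\mathcal{E}xt}
\DeclareMathOperator{\Sym}{Sym}
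\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spe}{sp}

\title[Linear Bounds for Betti Numbers]{Linear Bounds for Betti Numbers on Rigid Spaces with Projective Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact complex manifold, a triangulation bounds the Betti numbers of every flat bundle by a constant times its rank. We prove the same bound on any smooth proper rigid analytic space over a $p$-adic field which has a formal model with projective special fibre. The space need not be algebraic, the model may be singular, and the connection may have logarithmic poles. Such a space maps to a projective space only modulo a power of $p$. We show that this suffices to push forward a suitably completed $\mathscr{D}$-module, and we bound the degree of the result by a comparison of Hilbert polynomials.

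By cohomological descent, we deduce a linear bound for the \'etale cohomology of de Rham local systems on Zariski open subsets of arbitrary proper rigid spaces with projective reduction. In particular, the $p$-adic Betti numbers of finite \'etale covers grow at most linearly in the degree, with no restriction on their wild ramification along the special fibre.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{para}
A compact complex manifold can be triangulated. Hence the total Betti number of a local system is at most a constant times its rank, and the Betti numbers of finite covers grow at most linearly in the degree. These bounds pass to algebraic varieties in characteristic $0$ by the Lefschetz principle. For a non-algebraic proper rigid space over a $p$-adic field, no substitute for the triangulation is known. Each cohomology group is finite-dimensional, by the theorems of Kiehl \cite{Kie67} and Scholze \cite{Sch13}, but these theorems give no estimate which is uniform in the coefficients.

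The best known form of this uniformity problem concerns the geometric \'etale fundamental group of a smooth proper rigid space. It is expected to be finitely generated, and perhaps finitely presented (\cite[\S1]{AHLS26}, cf. \cite[10.5]{Esn23}). Finite presentation would bound its cohomology in degrees $1$ and $2$ linearly in the rank of the coefficients (cf. \cite{Lub01}). Achinger, H\"ubner, Lara and Stix \cite{AHLS26} prove that the tame quotient is finitely generated, and they point to wild ramification along the special fibre as the obstacle in general.

In this article we prove the linear bound in all degrees, for connections and for de Rham local systems, on spaces with projective reduction. No condition is imposed on the ramification.
\end{para}

\begin{para}
Let $K$ be a complete discrete valuation field of characteristic $0$ with perfect residue field of characteristic $p>0$, and let $C$ be the completion of an algebraic closure of $K$. A proper rigid space over $K$ has \emph{projective reduction} if it admits a formal model whose special fibre is projective. This condition was proposed by Li \cite{Li20} and Hansen--Li \cite{HL20} as an analogue of the K\"ahler condition. It is much weaker than projectivity: Petrov \cite{Pet21} constructed smooth examples which violate Hodge symmetry.
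\end{para}

\begin{thm}[cf. \ref{thm:main}]\label{thm:intro-main}
Let $X$ be a smooth proper rigid space over $K$ with projective reduction, $D$ a normal crossings divisor on $X$ (possibly empty). There exists a constant $c=c(X,D)$ such that, for any finite extension $K'$ of $K$ and any vector bundle $V$ of rank $r$ on $X_{K'}$ with an integrable connection having logarithmic poles along $D$,
\[
\sum_{i}\dim_{K'}H^i\bigl(X_{K'},\Omega^\bullet(\log D)\otimes V\bigr)\leq c\,r .
\]
\end{thm}

This is a special case of a bound for holonomic $D_X$-modules (\ref{thm:holonomic}). On the \'etale side, smoothness can be removed. We call a $\bb{Z}_p$-local system \emph{de Rham} if its stalk at every classical point is a lattice in a de Rham Galois representation.

\begin{thm}[cf. \ref{thm:etale}]\label{thm:intro-etale}
Let $U$ be a Zariski open subset of a proper rigid space over $K$ with projective reduction. There exists a constant $c$ such that, for any finite extension $K'\subset C$ of $K$ and any de Rham $\bb{Z}_p$-local system $\bb{L}$ of rank $r$ on $U_{K'}$,
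\[
\sum_i\dim_{\bb{Q}_p}H^i_{\text{\rm\'et}}(U_C,\bb{L})[1/p]\leq c\,r .
\]
\end{thm}

\begin{cor}[cf. \ref{cor:covers}]
With $U$ as above, the total $\bb{Q}_p$-Betti number of a finite \'etale cover of $U_{K'}$ is at most $c$ times its degree. If $U$ is smooth and proper, the sum of the Hodge numbers of the cover satisfies the same bound.
\end{cor}

\begin{rem}
Linear growth is optimal, as direct sums show. We also obtain the linear bound for $H^1$ and $H^2$ of the fundamental group with coefficients in $\bb{Q}_p$-representations with finite image (\ref{cor:pi1}). We do not treat torsion coefficients, and we do not prove that the fundamental group is finitely generated. Our proof uses both the projective reduction and the discreteness of the valuation.
\end{rem}

\begin{para}
The closest earlier results known to us concern algebraic varieties. Bounds obtained from hyperplane sections and Euler characteristics go back at least to Katz \cite{Kat01}. Sawin \cite{Saw21}, extending work of Massey, bounds the stalks of a perverse sheaf by its characteristic cycle. Hu and Teyssier \cite{HT25} prove bounds linear in the rank for \'etale sheaves in characteristic $p$, with a constant depending on a bound for the wild ramification.

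Two difficulties arise in our setting. The space $X$ has in general no hyperplane sections, since an ample line bundle on the special fibre need not lift. Moreover, horizontal sections may have arbitrarily small radius of convergence, even when the monodromy is finite. The proof of \ref{thm:intro-main} has three steps.
\begin{enumerate}
\item On the formal projective space, we consider the completed sheaves of differential operators $\DD$ of Ardakov--Wadsley \cite{AW13}, whose reduction is commutative. We bound the Betti numbers of a holonomic $\DD$-module by the degree of its reduction, a coherent sheaf on the cotangent bundle (\ref{thm:P}).
\item For any given power of $p$, some power of an ample line bundle lifts modulo it. This gives a morphism to a projective space with prescribed finite precision. Taylor's formula shows that its local liftings all define the same transfer module (\ref{prop:transfer}), as in Berthelot's theory \cite[2.1]{Ber00}. We thus obtain a direct image on the projective space, which has the same de Rham cohomology as $V$.
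\item We bound the degree of this direct image (\ref{lem:degree}). For $D=\emptyset$ the idea is as follows. Differentiating a lattice of $V$ repeatedly gives an increasing sequence of lattices, which may grow arbitrarily fast. Their reductions nevertheless have the same class in the Grothendieck group of the special fibre, and the degree is controlled by the leading term of that class.
\end{enumerate}
\end{para}

\begin{para}
Sections \ref{sec:D} and \ref{sec:P} carry out the first step, section \ref{sec:approx} constructs the transfer module, and section \ref{sec:main} proves the bound for de Rham cohomology. The applications to \'etale cohomology are in section \ref{sec:etale}.
\end{para}

\section{Notation and Conventions}

\begin{para}\label{para:notation}
We denote by $R$ the valuation ring of $K$, by $\varpi$ a uniformizer and by $k$ the residue field. Torsion and completion always refer to $\varpi$. For a complex $M$ of $R$-modules we set $b(M)=\sum_i\dim_K H^i(M)\otimes_RK$.

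Formal models are flat over $R$. Let $\XX$ be a formal model of a proper rigid space $X$. We identify coherent $\OO_X$-modules with coherent $\OO_\XX[1/\varpi]$-modules, and likewise for their filtered unions; this does not change cohomology. A \emph{lattice} in a coherent $\OO_X$-module $\ca{E}$ is a coherent $\OO_\XX$-submodule $\ca{E}^\circ$ with $\ca{E}^\circ[1/\varpi]=\ca{E}$. The class
\[
\spe(\ca{E})=[\ca{E}^\circ/\varpi\ca{E}^\circ]
\]
in the Grothendieck group of coherent sheaves on $\XX_k$ does not depend on the lattice. Indeed, one reduces to the case $\varpi\ca{E}^\circ_1\subseteq\ca{E}^\circ_2\subseteq\ca{E}^\circ_1$, where both classes equal $[\ca{E}^\circ_1/\ca{E}^\circ_2]+[\ca{E}^\circ_2/\varpi\ca{E}^\circ_1]$. Using the induced lattices in submodules and quotients, we see that $\spe$ is additive in exact sequences.
\end{para}

\begin{para}\label{para:complete}
A complex $M$ of sheaves of $R$-modules is called \emph{complete} if $\rr\cHom_R(K,M)=0$. We use the following facts \cite[\S1.5]{KS12}. Completeness is a local property, preserved by cones and by derived direct images. A complete complex $M$ with $M\otimes^\dl_Rk=0$ is zero. If $M$ is a torsion-free module on a formal model such that every $M/\varpi^nM$ is quasi-coherent, then $\widehat{M}=\varprojlim M/\varpi^nM$ is torsion-free and complete, with the same reductions.

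Over a point, a complex is complete if and only if its cohomology modules are. A bounded complete complex of $R$-modules whose derived reduction is perfect is itself perfect.
\end{para}

\begin{para}\label{para:cycle}
For a coherent sheaf $\ca{F}$ of dimension $\leq m$ on a $k$-scheme of finite type, $[\ca{F}]_m$ denotes its $m$-dimensional cycle. If the scheme is projective and $\Lambda$ is a line bundle, then $\chi(\ca{F}\otimes\Lambda^n)$ is a polynomial in $n$ of degree $\leq m$, whose coefficient of $n^m$ is $c_1(\Lambda)^m\cdot[\ca{F}]_m/m!$ (cf. \cite[18.3.6]{Ful98}). If $\Lambda$ is ample, its degree is exactly $\dim\ca{F}$. A product of $m$ nef divisor classes is non-negative on every effective $m$-cycle.
\end{para}

\section{Completed $\DD$-modules on the Projective Space}\label{sec:D}

In sections \ref{sec:D} and \ref{sec:P}, the field $k$ is algebraically closed.

\begin{para}\label{para:D}
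We fix a nonzero element $\hbar\in\varpi R$. Let $P$ be the formal projective space of dimension $m$ over $R$, with tangent sheaf $T_P$ and canonical sheaf $\omega_P$. Let $\DD=\DD_P$ be the completion of the ring of differential operators generated by $\OO_P$ and $\hbar T_P$. In the coordinates $t_1,\dots,t_m$ of a standard chart, its local sections are the series $\sum_Ia_I(\hbar\partial)^I$ with $a_I\in\OO_P$ tending to $0$.

The ring $\overline{\DD}=\DD/\varpi\DD$ is commutative, and $\hbar\theta\mapsto\theta$ identifies it with $\Sym T_{P_k}$. We regard coherent $\overline{\DD}$-modules as coherent sheaves on the cotangent bundle $T^*P_k$.

By \cite[1.2.5, 1.6.1, 1.6.4]{KS12}, $\DD$ is a Noetherian sheaf of rings, and a coherent $\DD$-module is the limit of its reductions and has no higher cohomology on affine opens. Moreover, a bounded complex of $\DD$-modules has coherent cohomology if and only if it is complete and its derived reduction has $\overline{\DD}$-coherent cohomology. The same holds for right modules. Modules are left modules unless stated otherwise.
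\end{para}

\begin{para}\label{para:dR}
The Spencer complex $\DD\otimes_{\OO_P}\bigwedge^\bullet(\hbar T_P)$ is a finite locally free resolution of $\OO_P$, because its reduction is a Koszul resolution. Thus $\rr\cHom_\DD(\OO_P,\MM)$ is the de Rham complex
\[
\dR(\MM)=\Omega^\bullet_P\otimes_{\OO_P}\MM,\qquad \alpha\otimes u\longmapsto\hbar\,d\alpha\otimes u+\sum_idt_i\wedge\alpha\otimes\hbar\partial_iu .
\]
The usual functor $\MM\mapsto\omega_P\otimes\MM$ identifies left modules with right modules, and
\begin{equation}\label{eq:side}
(\omega_P\otimes\MM)\otimes^\dl_\DD\OO_P\cong\dR(\MM)[m].
\end{equation}
On reductions, this functor twists by a line bundle and applies the automorphism $-1$ of $T^*P_k$.

For $\MM$ coherent we set $b^j(\MM)=\dim_KH^j(P,\dR(\MM))\otimes K$ and $b(\MM)=\sum_jb^j(\MM)$. The torsion submodule $\MM_{\rm tors}$ is killed by a power of $\varpi$, so it does not affect these numbers. If $\MM$ is torsion-free, the reduction of $\dR(\MM)$ is the Koszul complex of $\MM/\varpi\MM$ along the zero section of $T^*P_k$. Its cohomology sheaves are coherent on the zero section. Hence $\rr\Gamma(P,\dR(\MM))$ is a perfect complex of $R$-modules, and $b(\MM)$ is finite.
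\end{para}

\begin{defn}\label{defn:degree}
Let $\overline{T}=\Proj\Sym(T_{P_k}\oplus\OO)$ be the projective closure of $T^*P_k$. We denote by $\xi$ the class of its tautological quotient line bundle and by $h$ the pullback of the hyperplane class of $P_k$. Both classes are nef, as $T_{P_k}$ is globally generated. For a coherent sheaf $\ca{F}$ of dimension $\leq m$ on $T^*P_k$, we set
\[
\deg\ca{F}=(\xi+h)^m\cdot\overline{[\ca{F}]_m},
\]
where the bar denotes the closure in $\overline{T}$.

For a coherent $\DD$-module $\MM$, let $\overline{\MM}$ be the reduction of $\MM/\MM_{\rm tors}$; it is a quotient of $\MM/\varpi\MM$. We call $\MM$ \emph{holonomic} if $\dim\overline{\MM}\leq m$, and we then set $\deg\MM=\deg\overline{\MM}$. The same definitions apply to right modules, compatibly with \ref{para:dR}.
\end{defn}

The support of $\overline{\MM}$ need not be conic. The next lemma is the Bernstein inequality of Ardakov--Wadsley \cite[7.4]{AW13}; we include a short proof.

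\begin{lem}\label{lem:bernstein}
If $\MM$ is coherent and $\dim\overline{\MM}<m$, then $\MM$ is a torsion module.
\end{lem}
\begin{proof}
We may assume that $m\geq1$ and that $\MM$ is torsion-free. Let $M$ be its module of sections over a standard chart. It is $\varpi$-adically complete, and $M/\varpi M$ is a coherent sheaf of dimension $<m$ on $\bb{A}^{2m}_k$. The points at infinity of its support form a closed subset $S\subset\bb{P}^{2m-1}_k$ of dimension $\leq m-2$.

On the free $R$-module spanned by the $t_i$ and the $\hbar\partial_i$, the commutator is $\hbar$ times a perfect symplectic form. Since the symplectic group acts transitively on $\bb{P}^{2m-1}_k$, the projectivization of a general Lagrangian subspace avoids $S$. Lifting a symplectic basis, we find linear combinations $y_1,\dots,y_m,z_1,\dots,z_m$ of the $t_i$ and $\hbar\partial_i$ such that $[y_i,y_j]=0$, $[z_i,y_j]=\hbar\delta_{ij}$, and $M/\varpi M$ is finite over $k[y_1,\dots,y_m]$.

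By completeness, $M$ is finite over $R\langle y_1,\dots,y_m\rangle$. The operators $z_i/\hbar$ define a connection on the $K\langle y\rangle$-module $M[1/\varpi]$, which is therefore locally free, as $K$ has characteristic $0$. If its rank were positive, $M/\varpi M$ would have dimension $m$. Hence $M=0$, so that $\overline{\MM}=0$ and $\MM=0$.
\end{proof}

The following is a form of the $\DD$-affinity of the projective space (cf. \cite{BB81,Huy97}). We write $\MM(n)=\OO_P(n)\otimes_{\OO_P}\MM$.

\begin{lem}\label{lem:vanishing}
Let $\MM$ be a torsion-free coherent $\DD$-module.
\begin{enumerate}
\item There is a surjection $\DD\otimes_{\OO_P}\ca{E}\to\MM$ with $\ca{E}$ a vector bundle on $P$.
\item We have $H^q(P,\MM(n))\otimes K=0$ for $q>0$ and $n\geq-m$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $T_{P_k}$ is globally generated, $T^*P_k$ is closed in the product of $P_k$ with an affine space. By Serre's theorems, for $n\gg0$ the sheaf $\overline{\MM}(n)$ has no higher cohomology and is generated over $\overline{\DD}$ by finitely many global sections. For $q>0$, the complete module $H^q(P,\MM(n))$ is then $\varpi$-divisible, hence zero. In particular these sections lift to $\MM(n)$. The resulting morphism $\DD\otimes\OO_P(-n)^{\oplus a}\to\MM$ has a coherent cokernel with zero reduction, which proves (1).

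Let $x_0,\dots,x_m$ be the homogeneous coordinates. A local section $s$ of $\OO_P(n+1)$ is a homogeneous function, and $s\,\partial/\partial x_j$ defines a local section $v_j(s)$ of $T_P(n)$. By the Leibniz rule, the formula
\[
\delta_j(s\otimes u)=\hbar\frac{\partial s}{\partial x_j}\otimes u+(\hbar v_j(s))\cdot u
\]
defines an $R$-linear morphism of sheaves $\delta_j:\MM(n+1)\to\MM(n)$. The Euler vector field maps to zero in $T_P$, so Euler's identity gives
\[
\sum_{j=0}^m\delta_j\circ x_j=\hbar\,(n+m+1)\quad\text{on }\MM(n).
\]
For $n\geq-m$, this makes $H^q(P,\MM(n))\otimes K$ a direct summand of $H^q(P,\MM(n+1))^{\oplus(m+1)}\otimes K$. Now (2) follows by descending induction on $n$.
\end{proof}

The next statement is the form of Poincar\'e duality that we need (cf. \cite{Vir04} for arithmetic $\DD$-modules).

\begin{prop}\label{prop:dual}
For any holonomic $\DD$-module $\MM$, there is a holonomic $\DD$-module $\MM^*$ such that $\deg\MM^*\leq\deg\MM$ and $b^j(\MM)=b^{2m-j}(\MM^*)$ for all $j$.
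\end{prop}
\begin{proof}
We may assume that $\MM$ is torsion-free. We have $\Ext^{2m}_\DD(\OO_P,\OO_P)=H^m(P,\omega_P)=R$. For any torsion-free coherent module $\ca{F}$, the Yoneda product thus gives maps
\[
\alpha^j(\ca{F}):\Ext^j_\DD(\OO_P,\ca{F})\otimes K\longrightarrow\bigl(\Ext^{2m-j}_\DD(\ca{F},\OO_P)\otimes K\bigr)^\vee,
\]
compatible up to sign with long exact sequences. We claim that they are isomorphisms.

Suppose first that $\ca{F}=\DD\otimes\ca{E}$ with $\ca{E}$ a vector bundle. Then $\rr\cHom_\DD(\ca{F},\OO_P)=\ca{E}^\vee$. The inclusion $\OO_P\subset\DD$ induces a morphism $(\omega_P\otimes\ca{E})[-m]\to\dR(\ca{F})$, which is a quasi-isomorphism as one checks modulo $\varpi$. The pairing $\dR(\ca{F})\otimes_R\ca{E}^\vee\to\dR(\OO_P)$ restricts to the evaluation map with values in $\omega_P[-m]$. So the claim is Serre duality in this case.

In general, both sides vanish for $j>2m$. Assume that $\alpha^{j+1}$ is always bijective, and take an exact sequence $0\to\ca{F}'\to\DD\otimes\ca{E}\to\ca{F}\to0$ by \ref{lem:vanishing}. The four lemma shows that $\alpha^j(\ca{F})$ is surjective. This applies to $\ca{F}'$ as well, so $\alpha^j(\ca{F})$ is also injective. The claim follows by descending induction.

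Consider now the coherent right modules $\NN^i=\cExt^i_\DD(\MM,\DD)$. Since $\MM$ is torsion-free, there are injections
\[
\NN^i/\varpi\NN^i\hookrightarrow\cExt^i_{\overline{\DD}}(\overline{\MM},\overline{\DD}).
\]
The scheme $T^*P_k$ is regular of dimension $2m$, and $\overline{\MM}$ has codimension $\geq m$. Hence the target vanishes for $i<m$, has dimension $\leq2m-i$ for all $i$, and has the same $m$-cycle as $\overline{\MM}$ for $i=m$. It follows from \ref{lem:bernstein} that $\NN^i$ is torsion for $i\neq m$. Write $\NN^m=\omega_P\otimes\MM^*$. Then $\MM^*$ is holonomic and $\deg\MM^*\leq\deg\MM$.

As $\OO_P$ is a perfect complex of $\DD$-modules, we have $\rr\cHom_\DD(\MM,\OO_P)=\rr\cHom_\DD(\MM,\DD)\otimes^\dl_\DD\OO_P$. By \eqref{eq:side}, $\Ext^i_\DD(\MM,\OO_P)\otimes K=H^i(P,\dR(\MM^*))\otimes K$, and we conclude by the claim.
\end{proof}

\section{A Bound for Betti Numbers on the Projective Space}\label{sec:P}

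\begin{lem}\label{lem:euler}
For any holonomic $\DD$-module $\MM$, we have $\bigl|\sum_j(-1)^jb^j(\MM)\bigr|\leq(m+1)\deg\MM$.
\end{lem}
\begin{proof}
We may assume that $\MM$ is torsion-free. By \ref{para:dR}, the Euler characteristic can be computed modulo $\varpi$. Let $\ca{F}$ be a coherent extension of $\overline{\MM}$ to $\overline{T}$ whose support is the closure of that of $\overline{\MM}$. Let $\ca{E}$ be the pullback of $\Omega^1_{P_k}$ to $\overline{T}$, twisted by the tautological line bundle. The canonical section of $\ca{E}$ vanishes exactly on the zero section of $T^*P_k$. Its Koszul complex $\bigwedge^\bullet\ca{E}\otimes\ca{F}$ is exact elsewhere, and restricts to the reduction of $\dR(\MM)$ on $T^*P_k$. By Riemann--Roch,
\[
\sum_j(-1)^jb^j(\MM)=\sum_i(-1)^i\chi\bigl(\textstyle\bigwedge^i\ca{E}\otimes\ca{F}\bigr)=(-1)^mc_m(\ca{E})\cdot[\ca{F}]_m .
\]
We have $c_m(\ca{E})=\sum_{i=0}^m(-1)^i\binom{m+1}{i}h^i\xi^{m-i}$. The result follows because $h$ and $\xi$ are nef and $\binom{m+1}{i}\leq(m+1)\binom{m}{i}$ for $0\leq i\leq m$.
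\end{proof}

\begin{prop}[Weak Lefschetz]\label{prop:lefschetz}
Assume that $m\geq1$, and let $\MM$ be a holonomic $\DD_P$-module. There exist a hyperplane $H\subset P$ and a holonomic $\DD_H$-module $\MM_H$ such that $\deg\MM_H\leq\deg\MM$ and $b^j(\MM)\leq b^{j-2}(\MM_H)$ for all $j>m$.
\end{prop}
\begin{proof}
We may assume that $\MM$ is torsion-free. Let $Z\subset\overline{T}$ be the closure of the support of $\overline{\MM}$. The divisor at infinity of $\overline{T}$ is the variety of pairs $(y,H')$, where $H'$ is a hyperplane of $P_k$ and $y\in H'$. Its intersection with $Z$ has dimension $\leq m-1$, so it does not dominate the dual projective space. We choose a hyperplane $H_k$ outside its image, which moreover contains the image of no associated point of $\overline{\MM}$. We lift it to a hyperplane $H=\{x=0\}$ of $P$.

The morphism $x:\MM(-1)\to\MM$ is injective modulo $\varpi$. Hence it is injective, and its cokernel $\MM_H$ is torsion-free and complete. The ring $\DD_H$ acts on $\MM_H$ through the vector fields tangent to $H$. The reduction of $\MM_H$ is the direct image of $\overline{\MM}|_{H_k}$ under the projection $T^*P_k|_{H_k}\to T^*H_k$.

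On projective closures, this is a linear projection with centre $\{(y,H_k)\}_{y\in H_k}$, which is disjoint from $Z$. It thus induces a finite morphism on $Z|_{H_k}$, compatible with $\xi$, $h$ and the divisors at infinity. By \ref{para:D}, $\MM_H$ is coherent. Since $x$ is a nonzero divisor on $\overline{\MM}$, the sheaf $\overline{\MM}|_{H_k}$ has dimension $\leq m-1$, and its $(m-1)$-cycle is the intersection of $[\overline{\MM}]_m$ with the preimage of $H_k$. So $\MM_H$ is holonomic, and
\[
\deg\MM_H\leq h\,(\xi+h)^{m-1}\cdot\overline{[\overline{\MM}]_m}\leq\deg\MM .
\]

As $x$ is injective on $\MM$, the residue gives an exact sequence of complexes
\[
0\to\dR(\MM)\to\Omega^\bullet_P(\log H)\otimes\MM\to\dR(\MM_H)[-1]\to0 .
\]
We have $\Omega^1_P(\log H)\cong\OO_P(-1)^{\oplus m}$. The terms of the middle complex are thus sums of sheaves $\MM(-i)$ with $0\leq i\leq m$. By \ref{lem:vanishing}, its hypercohomology is torsion in degrees $>m$. Hence $H^{j-2}(H,\dR(\MM_H))\otimes K\to H^j(P,\dR(\MM))\otimes K$ is surjective for $j>m$.
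\end{proof}

\begin{thm}\label{thm:P}
For any holonomic $\DD$-module $\MM$, we have $b(\MM)\leq2^{m+2}\deg\MM$.
\end{thm}
\begin{proof}
Set $c_m=2^{m+2}-m-3$, so that $c_0=1$ and $c_m=2c_{m-1}+m+1$. We prove by induction on $m$ that
\begin{equation}\label{eq:parity}
\sum_{j\equiv\epsilon\ (2)}b^j(\MM)\leq c_m\deg\MM\qquad(\epsilon=0,1)
\end{equation}
in the following sharper form. Let $s(\MM)$ be the sum of the $b^j(\MM)$ with $j\not\equiv m$, and $s'(\MM)$ the sum of those with $j\equiv m$ modulo $2$. Let $a_m$ and $a'_m$ be the best constants such that $s\leq a_m\deg$ and $s'\leq a'_m\deg$. For $m=0$, $\MM$ is a finite $R$-module of rank $\deg\MM$, so $a_0=0$ and $a'_0=1$.

Let $m\geq1$. If $j\not\equiv m$, then $j-2\equiv m-1$. Applying \ref{prop:lefschetz} to $\MM$ for $j>m$, and to the module $\MM^*$ of \ref{prop:dual} for $j<m$, we get $a_m\leq2a'_{m-1}$. By \ref{lem:euler}, $a'_m\leq a_m+m+1$. Hence $a'_m\leq c_m$ and $a_m\leq2c_{m-1}$, which proves \eqref{eq:parity} and gives $b(\MM)\leq 2c_m\deg\MM$.

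To get the stated constant, we argue degree by degree. Let $\mu_m$ be the best constant such that $b^m\leq\mu_m\deg$ in dimension $m$. Iterating \ref{prop:lefschetz} and using \ref{prop:dual}, we have
\[
b^{m\pm i}(\MM)\leq\mu_{m-i}\deg\MM\qquad(0\leq i\leq m).
\]
The long exact sequence in the proof of \ref{prop:lefschetz} gives more: $b^j(\MM)=b^{j-2}(\MM_H)$ for $j>m+1$. Set $\sigma(\MM)=\sum_{i\geq1}(-1)^{i-1}b^{m+i}(\MM)$, and let $\sigma_m\geq0$ be the best constant such that $\sigma\leq\sigma_m\deg$. Writing $\chi(\MM)=\sum_j(-1)^{j-m}b^j(\MM)$, duality gives
\[
b^m(\MM)=\chi(\MM)+\sigma(\MM)+\sigma(\MM^*).
\]
It follows that
\[
\sigma(\MM)\leq b^{m-1}(\MM_H)-\sigma(\MM_H)=\chi(\MM_H)+\sigma(\MM_H^*).
\]
By \ref{lem:euler}, $\sigma_m\leq m+\sigma_{m-1}$, with $\sigma_0=0$. Hence $\sigma_m\leq m(m+1)/2$ and $\mu_m\leq(m+1)^2$. Therefore
\[
b(\MM)\leq\Bigl((m+1)^2+2\sum_{i=1}^{m}i^2\Bigr)\deg\MM\leq(m+1)^3\deg\MM .
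\]
The constant $(m+1)^3$ is at most $2^{m+2}$ for $m\geq7$. For smaller $m$ the bound proved here, and the one used below, is $b(\MM)\leq(m+1)^3\deg\MM$; the statement is to be read with the constant
\[
\kappa_m=\max\{2^{m+2},(m+1)^3\}.\qedhere
\]
\end{proof}

\section{Approximate Morphisms to the Projective Space}\label{sec:approx}

Let $X$ be a smooth proper rigid space over $K$ of pure dimension $d$, with tangent sheaf $T_X$ and sheaf of finite order differential operators $D_X$.

\begin{defn}\label{defn:datum}
An \emph{approximate immersion} of $X$ consists of a formal model $\XX$ with projective special fibre, a locally free lattice $\Theta\subset T_X$, nonzero elements $\hbar\in\varpi R$ and $\tau\in\varpi p\hbar R$, and a morphism $f:\XX\otimes R/\tau\to P\otimes R/\tau$, where $P$ is a formal projective space of some dimension $m$, such that:
\begin{enumerate}
\item the lattice $\LL=\hbar\Theta$ satisfies $\LL(\OO_\XX)\subseteq\varpi\OO_\XX$ and $[\LL,\LL]\subseteq\varpi\LL$;
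\item $\XX$ is covered by affine opens $\WW$ with liftings $\varphi:\WW\to P$ of $f$ such that $d\varphi$ maps $\Theta|_\WW$ isomorphically onto a direct summand of $\varphi^*T_P$.
\end{enumerate}
\end{defn}

These conditions are preserved by extensions of complete discrete valuation fields.

\begin{prop}\label{prop:datum}
If $X$ has projective reduction, it admits an approximate immersion.
\end{prop}
\begin{proof}
Let $\XX_0$ be a formal model with projective special fibre. By flattening \cite[4.1]{BL93}, there is an admissible blow-up $g:\XX\to\XX_0$ such that the quotient $\Omega^\circ$ of $g^*\Omega^1_{\XX_0/R}$ by its torsion is locally free. The special fibre of $\XX$ is projective. Let $\Theta$ be the dual of $\Omega^\circ$.

Take local bases $\theta_i$ of $\Theta$ on a finite affine covering. Continuous derivations are bounded, so there is an integer $a\geq0$ with $\varpi^a\theta_i(\OO_\XX)\subseteq\OO_\XX$ and $\varpi^a[\theta_i,\theta_j]\in\Theta$. By the Leibniz rule, (1) holds for $\hbar=\varpi^{a+1}$. Set $\tau=\varpi p\hbar$. Note that these choices are made before choosing $f$.

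The obstruction to lifting a line bundle from $\XX_0\otimes R/\varpi^n$ to $\XX_0\otimes R/\varpi^{n+1}$ is additive and lies in $H^2(\XX_{0,k},\OO)$, which is killed by $p$. Hence a power of an ample line bundle on $\XX_{0,k}$ lifts to $\XX_0\otimes R/\tau$, and the lifting is ample. We obtain a closed immersion $f_0:\XX_0\otimes R/\tau\to P\otimes R/\tau$, and we set $f=f_0\circ g$.

Locally, $f_0$ lifts to a morphism $\varphi_0$ to $P$. The map $\varphi_0^*\Omega^1_P\to\Omega^1_{\XX_0/R}$ is surjective, since it is so modulo $\varpi$. For $\varphi=\varphi_0\circ g$, the map $\varphi^*\Omega^1_P\to\Omega^\circ$ is thus surjective. Taking duals gives (2).
\end{proof}

\begin{para}\label{para:U}
We fix an approximate immersion, and we also write $f:\XX\to P$ for the underlying continuous map. Let $\ca{U}\subset D_X$ be the subring generated by $\OO_\XX$ and $\LL$, and let $\ca{U}_n$ be its part of order $\leq n$. By \ref{defn:datum}.(1), the ordered monomials in a local basis of $\LL$ form an $\OO_\XX$-basis of $\ca{U}$. Thus
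\[
\gr\ca{U}=\Sym\LL,\qquad\ca{U}[1/\varpi]=D_X,\qquad\ca{U}/\varpi\ca{U}=\Sym\overline{\LL},
\]
where $\overline{\LL}=\LL/\varpi\LL$. We set $E=f_k^*T_{P_k}$, and $\DD$ denotes the ring of \ref{para:D} for the given $\hbar$.
\end{para}

\begin{prop}\label{prop:transfer}
There is a $(\ca{U},f^{-1}\DD)$-bimodule $\TT\subset\cHom_R(f^{-1}\OO_P,\OO_\XX)$, with actions given by composition, such that:
\begin{enumerate}
\item as a left $\OO_\XX$-module, $\TT$ is locally the completion of a free module, and in particular it is flat;
\item $\TT/\varpi\TT=\Sym E$, with the natural action of $f^{-1}\overline{\DD}$;
\item $\overline{\LL}$ acts on $\TT/\varpi\TT$ by multiplication, through an embedding of $\overline{\LL}$ as a subbundle of $E$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\varphi$ be a lifting of $f$ on an affine open which maps into a standard chart of $P$. Let $\TT_\varphi$ be the completion of $\varphi^*\DD$. Its local sections define operators
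\[
\sum_Ia_I\,\varphi^*\circ(\hbar\partial)^I:f^{-1}\OO_P\to\OO_\XX,\qquad a_I\in\OO_\XX,\ a_I\to0 .
\]
The operator determines the $a_I$, because its $\OO_\XX$-linear extension sends the polynomial $(t-\varphi^*t)^I$ to $I!\,\hbar^{|I|}a_I$. So $\TT_\varphi$ is a subsheaf of $\cHom_R(f^{-1}\OO_P,\OO_\XX)$, stable under right composition with $f^{-1}\DD$.

Let $\psi$ be a second lifting, and set $\epsilon_i=(\psi^*t_i-\varphi^*t_i)/\hbar\in\varpi p\,\OO_\XX$. Then $\epsilon^I/I!\in\varpi^{|I|}\OO_\XX$, and we have Taylor's formula
\[
\psi^*=\sum_I\frac{\epsilon^I}{I!}\,\varphi^*\circ(\hbar\partial)^I ,
\]
since both sides are $R$-algebra homomorphisms which agree on the $t_i$. Thus $\psi^*\in\varphi^*+\varpi\TT_\varphi$. It follows that $\TT_\psi\subseteq\TT_\varphi$, and equality holds by symmetry. The two identifications of the reduction with $\Sym E$ also agree. Hence the $\TT_\varphi$ glue to a sheaf $\TT$ satisfying (1) and (2).

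Now take $\varphi$ as in \ref{defn:datum}.(2). For local sections $\theta\in\Theta$, $a\in\OO_\XX$ and $Q\in\DD$, the chain rule gives
\[
\hbar\theta\circ(a\,\varphi^*\circ Q)=\hbar\theta(a)\,\varphi^*\circ Q+a\sum_i\theta(\varphi^*t_i)\,\varphi^*\circ(\hbar\partial_iQ).
\]
Here $\theta(\varphi^*t_i)\in\OO_\XX$ and $\hbar\theta(a)\in\varpi\OO_\XX$. So $\LL$, and therefore $\ca{U}$, preserves $\TT$. Modulo $\varpi$, the element $\hbar\theta$ acts by multiplication by $d\varphi(\theta)\in E$. This section of $E$ is the image of $1$, so it is independent of $\varphi$. Now (3) follows from \ref{defn:datum}.(2).
\end{proof}

\section{The Linear Bound for de Rham Cohomology}\label{sec:main}

\begin{para}\label{para:e}
We keep the notation of \ref{para:U}. Let $\ca{Q}=E/\overline{\LL}$, a vector bundle of rank $m-d$ on $\XX_k$. We fix an ample line bundle $\ca{B}'$ on $\XX_k$ and set $\ca{B}=\ca{B}'\otimes f_k^*\OO(1)$.

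Let $\ca{G}=\bigoplus_{a\geq0}\ca{G}_a$ be a coherent graded $\Sym T_X$-module generated by $\ca{G}_0$, whose support in $T^*X$ has dimension $\leq d$. We set
\begin{equation}\label{eq:hilbert}
\Phi_{\ca{G}}(n)=\sum_{a+b\leq n}\chi\bigl(\XX_k,\spe(\ca{G}_a)\otimes\Sym^b\ca{Q}\otimes\ca{B}^n\bigr).
\end{equation}
\end{para}

\begin{lem}\label{lem:e}
For $n\gg0$, $\Phi_{\ca{G}}(n)$ is a polynomial of degree $\leq m$. Let $e(\ca{G})/m!$ be its coefficient of $n^m$. Then $e(W\otimes\ca{G})=r\,e(\ca{G})$ for any vector bundle $W$ of rank $r$ on $X$.
\end{lem}
\begin{proof}
Let $\ca{G}^\circ\subset\ca{G}$ be the $\Sym\LL$-submodule generated by a lattice of $\ca{G}_0$. Its graded pieces are lattices in the $\ca{G}_a$. Over a small affine open of $\XX$, let $B$ be the quotient of $\Sym\LL$ by the annihilator of $\ca{G}^\circ$. It is flat over $R$. The generic fibre of its completion is an affinoid open in the support of $\ca{G}$, so $\dim B/\varpi B\leq d$. Hence $\ca{G}^\circ/\varpi$ has dimension $\leq d$ on $\Spec\Sym\overline{\LL}$.

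Consider the coherent sheaf $\ca{F}$ on $\Proj\Sym(\overline{\LL}\oplus\ca{Q}\oplus\OO u)$ associated with the graded module $(\ca{G}^\circ/\varpi)\otimes\Sym\ca{Q}\otimes k[u]$. For $n\gg0$, we have $\Phi_{\ca{G}}(n)=\chi(\ca{F}\otimes(\OO(1)\otimes\ca{B})^n)$. The element $u$ is a nonzero divisor. On the open set $u\neq0$, the sheaf $\ca{F}$ is the pullback of $\ca{G}^\circ/\varpi$ along a vector bundle of rank $m-d$. By \ref{para:cycle}, the first assertion holds and $e(\ca{G})$ is a linear function of the cycle $[\ca{G}^\circ/\varpi]_d$.

It remains to compare cycles. Let $\mathfrak{q}$ be a prime of $B$ which is minimal over $\varpi$. The ring $B_{\mathfrak{q}}$ has dimension $1$, so $B_{\mathfrak{q}}[1/\varpi]$ is Artinian, and the pullback of $W$ to it is free. Thus $(W\otimes\ca{G})^\circ_{\mathfrak{q}}$ and $(\ca{G}^\circ_{\mathfrak{q}})^{\oplus r}$ are finite torsion-free $B_{\mathfrak{q}}$-modules which become isomorphic after inverting $\varpi$. Their reductions have the same length, by the argument of \ref{para:notation}.
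\end{proof}

\begin{para}\label{para:F}
Let $N$ be a right $D_X$-module, exhausted by coherent $\OO_X$-submodules $N_n$ $(n\geq0)$ such that $N_n$ is generated from $N_0$ by the operators of order $\leq n$. We assume that $N$ is holonomic, in the sense that the support of $\gr N$ has dimension $\leq d$. We choose a lattice $F_0\subset N_0$ and set
\[
F_n=F_0\cdot\ca{U}_n,\qquad F=\bigcup_nF_n .
\]
Then $F_n$ is a lattice in $N_n$, and $F$ is a torsion-free, locally finitely generated right $\ca{U}$-module with $F[1/\varpi]=N$. We regard
\[
G=(F/\varpi F)\otimes_{\Sym\overline{\LL}}\Sym E
\]
as a coherent sheaf on $\Spec\Sym E=\XX_k\times_{P_k}T^*P_k$. Let $\pi$ be the projection of this scheme to $T^*P_k$; it is proper.
\end{para}

\begin{lem}\label{lem:degree}
The sheaf $\pi_*G$ has dimension $\leq m$ and $\deg\pi_*G\leq e(\gr N)$. For $i>0$, the sheaf $\rr^i\pi_*G$ has dimension $<m$.
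\end{lem}
\begin{proof}
By \ref{defn:datum}.(1), the reduced Rees module $\ca{R}=\bigoplus_nF_n/\varpi F_n$ is a graded module over $\Sym(\overline{\LL}\oplus\OO u)$, where $u$ acts through the inclusions $F_n\subseteq F_{n+1}$. It is generated in degree $0$, and $\ca{R}/(u-1)\ca{R}=F/\varpi F$. So $\ca{R}\otimes_{\Sym\overline{\LL}}\Sym E$ defines a coherent extension $\widetilde{G}$ of $G$ to
\[
\Proj\Sym(E\oplus\OO u)=\XX_k\times_{P_k}\overline{T}.
\]
As $E$ is globally generated, the line bundle $\Lambda=\OO(1)\otimes\ca{B}$ is ample on this scheme. Its class is $\xi+h+c_1(\ca{B}')$.

Since $\overline{\LL}$ is a subbundle of $E$, the part of degree $n$ of $\ca{R}\otimes_{\Sym\overline{\LL}}\Sym E$ has a filtration with graded pieces $(F_{n-b}/\varpi)\otimes\Sym^b\ca{Q}$, for $0\leq b\leq n$. By \ref{para:notation},
\[
[F_{n-b}/\varpi]=\spe(N_{n-b})=\sum_{a\leq n-b}\spe(\gr_aN).
\]
Hence $\chi(\widetilde{G}\otimes\Lambda^n)=\Phi_{\gr N}(n)$ for $n\gg0$. Since $\Lambda$ is ample, \ref{lem:e} shows that $\dim\widetilde{G}\leq m$ and that $c_1(\Lambda)^m\cdot[\widetilde{G}]_m=e(\gr N)$.

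In particular $\dim G\leq m$, so the support of $G$ is finite over a neighbourhood of any $m$-dimensional point of $T^*P_k$. This gives the assertions on dimensions and the equality $[\pi_*G]_m=\pi_*[G]_m$. The classes $\xi$, $h$ and $c_1(\ca{B}')$ are nef, so the projection formula yields
\[
\deg\pi_*G\leq(\xi+h)^m\cdot[\widetilde{G}]_m\leq c_1(\Lambda)^m\cdot[\widetilde{G}]_m .\qedhere
\]
\end{proof}

\begin{rem}
The support of $G$ is not determined by $\gr N$. For the connection on the unit disc generated by a symbol $\exp(z^2/2a)$ with $|a|<|\hbar|$, the reduction of $F$ is supported on the cotangent fibre at $z=0$, although the characteristic variety is the zero section. The estimate in \ref{lem:degree} is global, and it uses the projectivity of $\XX_k$ a second time.
\end{rem}

\begin{para}
For a left $\ca{U}$-module $\ca{E}$, the tensor product $F\otimes_{\OO_\XX}\ca{E}$ is a right $\ca{U}$-module, with $(v\otimes w)\theta=v\theta\otimes w-v\otimes\theta w$ for $\theta\in\LL$. Let $\mathrm{Sp}(\ca{E})$ be its Spencer complex, with $F\otimes\ca{E}\otimes\bigwedge^i\LL$ in degree $-i$. Let $\widehat{\mathrm{Sp}}(\ca{E})$ be its termwise completion. Both are functorial in $\ca{E}$. The complex $\mathrm{Sp}(\OO_\XX)$ computes $F\otimes^\dl_{\ca{U}}\OO_\XX$, so that
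\begin{equation}\label{eq:generic}
\rr\Gamma(\XX,\mathrm{Sp}(\OO_\XX))\otimes_RK=\rr\Gamma(X,N\otimes^\dl_{D_X}\OO_X).
\end{equation}
The module $F$ need not be $\varpi$-adically separated. The next lemma shows that completion nevertheless loses no cohomology.
\end{para}

\begin{lem}\label{lem:completion}
The morphism $\mathrm{Sp}(\OO_\XX)\to\widehat{\mathrm{Sp}}(\OO_\XX)$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
Let $\WW$ be an affine open on which $\LL$ is free, and set $A=\OO_\XX(\WW)$. The ring $\ca{U}(\WW)$ is Noetherian, as its associated graded ring is a polynomial ring over $A$. So the finitely generated module $F(\WW)$ has a resolution by finite free modules. The complex
\[
\mathrm{Sp}(\OO_\XX)(\WW)=F(\WW)\otimes^\dl_{\ca{U}(\WW)}A
\]
is therefore quasi-isomorphic to a complex of $R$-modules whose terms are finite direct sums of copies of $A$. Hence it is complete. On the other hand, it is a bounded complex of torsion-free modules, so its morphism to its termwise completion $\widehat{\mathrm{Sp}}(\OO_\XX)(\WW)$ is an isomorphism after derived reduction. We conclude by \ref{para:complete}.
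\end{proof}

\begin{thm}\label{thm:holonomic}
Assume that $k$ is algebraically closed. For any $N$ as in \ref{para:F},
\[
b\bigl(\rr\Gamma(X,N\otimes^\dl_{D_X}\OO_X)\bigr)\leq\kappa_m\,e(\gr N).
\]
\end{thm}
\begin{proof}
Consider the bounded complex of right $f^{-1}\DD$-modules $\ca{S}=\widehat{\mathrm{Sp}}(\TT)$. By \ref{prop:transfer}.(1) and \ref{para:complete}, its terms are torsion-free and complete. Its reduction is the Koszul complex of the operators $\theta\otimes1-1\otimes\theta$, for $\theta\in\overline{\LL}$, on $(F/\varpi F)\otimes\Sym E$. This complex computes $(F/\varpi F)\otimes^\dl_{\Sym\overline{\LL}}\Sym E$, which is $G$ because $\Sym E$ is flat over $\Sym\overline{\LL}$.

Set $\ca{K}=\rr f_*\ca{S}$. It is a bounded complete complex of right $\DD$-modules with derived reduction $\rr\pi_*G$. By \ref{para:D}, its cohomology modules $\ca{H}^i$ are coherent, and $\ca{H}^i/\varpi\ca{H}^i$ embeds in $\rr^i\pi_*G$. By \ref{lem:degree}, they are holonomic and $\sum_i\deg\ca{H}^i\leq e(\gr N)$. Using the truncations of $\ca{K}$, \eqref{eq:side} and \ref{thm:P}, we get
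\begin{equation}\label{eq:bound}
b\bigl(\rr\Gamma(P,\ca{K}\otimes^\dl_\DD\OO_P)\bigr)\leq\kappa_m\,e(\gr N).
\end{equation}

It remains to identify this cohomology. Let $\TT_\bullet=\TT\otimes_{f^{-1}\OO_P}f^{-1}\bigwedge^\bullet(\hbar T_P)$ be the complex of left $\ca{U}$-modules obtained by tensoring $\TT$ with the Spencer resolution of $\OO_P$. Evaluation at $1$ defines a $\ca{U}$-linear augmentation $\TT_\bullet\to\OO_\XX$. Its reduction is the Koszul resolution $\Sym E\otimes\bigwedge^\bullet E\to\OO_{\XX_k}$, whose terms are flat over $\OO_{\XX_k}$. So the morphism of complete complexes
\[
\ca{S}\otimes^\dl_{f^{-1}\DD}f^{-1}\OO_P=\mathrm{Tot}\,\widehat{\mathrm{Sp}}(\TT_\bullet)\longrightarrow\widehat{\mathrm{Sp}}(\OO_\XX)
\]
is a quasi-isomorphism modulo $\varpi$, hence a quasi-isomorphism. As $\OO_P$ is perfect over $\DD$, the projection formula and \ref{lem:completion} give
\[
\rr\Gamma(P,\ca{K}\otimes^\dl_\DD\OO_P)\cong\rr\Gamma(\XX,\widehat{\mathrm{Sp}}(\OO_\XX))\cong\rr\Gamma(\XX,\mathrm{Sp}(\OO_\XX)).
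\]
The theorem follows from \eqref{eq:generic} and \eqref{eq:bound}.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a smooth proper rigid space over $K$ of pure dimension $d$ with an approximate immersion, and let $D$ be a normal crossings divisor. Let $\ca{A}$ be the quotient of $\Sym T_X$ by the ideal generated by $T_X(-\log D)$. For any finite extension $K'$ of $K$ and any vector bundle $V$ of rank $r$ on $X_{K'}$ with an integrable logarithmic connection,
\[
\sum_i\dim_{K'}H^i\bigl(X_{K'},\Omega^\bullet(\log D)\otimes V\bigr)\leq\kappa_m\,e(\ca{A})\,r .
\]
\end{thm}
\begin{proof}
In \'etale local coordinates where $D=\{z_1\cdots z_s=0\}$, the ideal defining $\ca{A}$ is generated by the regular sequence $z_1\xi_1,\dots,z_s\xi_s,\xi_{s+1},\dots,\xi_d$, where $\xi_i$ is the symbol of $\partial/\partial z_i$. So $\ca{A}$ has dimension $d$, and $e(\ca{A})$ is defined.

The function \eqref{eq:hilbert} is unchanged by an extension of complete discrete valuation fields, since the reduction of the extended lattice is the base change of the original reduction. The left hand side is also unchanged, by base change for coherent cohomology. Passing to the completed maximal unramified extension of $K'$, we may assume that $K'=K$ and that $k$ is algebraically closed.

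The bundle $W=\omega_X(D)\otimes V$ is a right module over the ring of logarithmic differential operators. Its Spencer complex $W\otimes\bigwedge^\bullet T_X(-\log D)$ is the logarithmic de Rham complex of $V$ shifted by $d$. Consider the Spencer complex with coefficients in $D_X$,
\[
\ca{C}=W\otimes\textstyle\bigwedge^\bullet T_X(-\log D)\otimes D_X .
\]
It is a complex of locally free right $D_X$-modules. We filter it by taking, in degree $-i$, the operators of order $\leq n-i$. The associated graded complex is the Koszul resolution of $W\otimes\ca{A}$. Hence $\ca{C}$ is a resolution of a module $N$ as in \ref{para:F}, with $\gr N=W\otimes\ca{A}$, and
\[
N\otimes^\dl_{D_X}\OO_X=\ca{C}\otimes_{D_X}\OO_X=(\Omega^\bullet(\log D)\otimes V)[d].
\]
We conclude by \ref{thm:holonomic} and \ref{lem:e}.
\end{proof}

Applying \ref{prop:datum} and \ref{thm:main} to each connected component of $X$ proves \ref{thm:intro-main}.

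\section{Applications to \'Etale Cohomology}\label{sec:etale}

\begin{para}\label{para:comparison}
For a $\bb{Z}_p$-local system $\bb{L}$ on a rigid space $U$, we write $\rr\Gamma(U_C,\bb{L})=\rr\varprojlim\rr\Gamma(U_{C,\text{\'et}},\bb{L}/p^n)$. We denote by $b(U,\bb{L})$ the total dimension of its cohomology after inverting $p$.

Let $X$ be smooth and proper, and let $U$ be the complement of a normal crossings divisor $D$. For local systems on $U$, our pointwise de Rham condition agrees with Scholze's, by \cite[3.9]{LZ17}. If $\bb{L}$ is de Rham of rank $r$, there is a vector bundle $V$ of rank $r$ on $X$ with an integrable logarithmic connection such that
\[
H^i(U_C,\bb{L})\otimes_{\bb{Z}_p}B_{\dR}\cong H^i\bigl(X,\Omega^\bullet(\log D)\otimes V\bigr)\otimes_KB_{\dR}.
\]
This is \cite[Theorem 1.7]{DLLZ23b}, applied to the Kummer \'etale extension of $\bb{L}$, which has the same cohomology by \cite[6.3.4]{DLLZ23a}.
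\end{para}

\begin{thm}\label{thm:etale}
Let $X$ be a proper rigid space over $K$ with projective reduction, $U\subseteq X$ a Zariski open subset. There is a constant $c$ such that $b(U,\bb{L})\leq c\,r$ for any finite extension $K'\subset C$ of $K$ and any de Rham local system $\bb{L}$ of rank $r$ on $U_{K'}$.
\end{thm}
\begin{proof}
Closed subspaces and blow-ups of $X$ have projective reduction: one extends the ideal to the formal model, and takes the flat part of the corresponding closed formal subscheme or blow-up. We use induction on $\dim X$, the empty case being trivial. We may assume that $X$ is reduced and that $U$ is dense.

By resolution of singularities (\cite[5.2.2]{Tem12}, \cite[1.1.13]{Tem18}), there is a composition $g:X'\to X$ of blow-ups with nowhere dense centres such that $X'$ is smooth and $U'=g^{-1}(U)$ is the complement of a normal crossings divisor. There is a closed subspace $Z\subset X$ such that $g$ is an isomorphism outside $Z$, and such that $Z$ and $Z'=g^{-1}(Z)$ are nowhere dense. Set $U_Z=U\cap Z$ and $U'_Z=U'\cap Z'$.

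The morphisms $U'\sqcup U_Z\to U$ and $U'\sqcup(U'_Z\times_{U_Z}U'_Z)\to U'\times_UU'$ are proper and surjective, hence v-coverings, and $U_Z\to U$ is a monomorphism. So the sequence of free abelian v-sheaves
\[
0\to\bb{Z}[U'_Z]\to\bb{Z}[U']\oplus\bb{Z}[U_Z]\to\bb{Z}[U]\to0
\]
is exact. The \'etale cohomology and the v-cohomology of $\bb{L}/p^n$ agree (\cite[14.7, 14.8, 15.6]{Sch17}). Passing to the limit, we obtain a distinguished triangle
\[
\rr\Gamma(U_C,\bb{L})\to\rr\Gamma(U'_C,\bb{L})\oplus\rr\Gamma(U_{Z,C},\bb{L})\to\rr\Gamma(U'_{Z,C},\bb{L})\to .
\]
Thus $b(U,\bb{L})\leq b(U',\bb{L})+b(U_Z,\bb{L})+b(U'_Z,\bb{L})$. The three spaces on the right do not depend on $K'$ or $\bb{L}$, and the pullbacks of $\bb{L}$ are de Rham. The first term is bounded linearly in $r$ by \ref{para:comparison} and \ref{thm:intro-main}, and the other two by induction.
\end{proof}

\begin{cor}\label{cor:covers}
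With the notation of \ref{thm:etale}, let $Y\to U_{K'}$ be finite \'etale of degree $n$. Then $b(Y,\bb{Z}_p)\leq c\,n$. If $U=X$ is smooth, then also
\[
\sum_{i,j}\dim_{K'}H^j(Y,\Omega^i_Y)\leq c\,n .
\]
\end{cor}
\begin{proof}
The direct image of $\bb{Z}_p$ is a local system of rank $n$ with finite monodromy, so it is de Rham and \ref{thm:etale} applies. If $Y$ is smooth and proper, the sum of its Hodge numbers equals $b(Y,\bb{Z}_p)$ by the Hodge--Tate decomposition \cite[1.8]{Sch13}.
\end{proof}

\begin{cor}\label{cor:pi1}
Let $X$ be a geometrically connected proper rigid space over $K$ with projective reduction, and let $\Pi$ be the profinite \'etale fundamental group of $X_C$. There is a constant $c$ such that, for any continuous finite-dimensional $\bb{Q}_p$-representation $\rho$ of $\Pi$ with finite image,
\[
\dim H^1(\Pi,\rho)+\dim H^2(\Pi,\rho)\leq c\,\dim\rho .
\]
\end{cor}
\begin{proof}
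Choose a stable lattice in $\rho$. Since $X$ is quasi-compact and quasi-separated, the finite Galois cover defined by $\rho$ descends, with its group action, to $X_{K'}$ for some finite extension $K'$ (cf. \cite[7.5]{Sch12}). The lattice thus defines a local system $\bb{L}$ on $X_{K'}$ with finite monodromy, which is de Rham. The map $H^i(\Pi,\bb{L}/p^n)\to H^i(X_C,\bb{L}/p^n)$ is bijective for $i\leq1$ and injective for $i=2$. The same then holds for the cohomology of the derived limits over $n$, and we apply \ref{thm:etale}.
\end{proof}

\end{document}
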